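\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{question}[subsection]{Question}
\theoremstyle{definition}
\newtheorem{example}[subsection]{Example}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{notation}[subsection]{Notation}

\def\CC{\mathbb{C}}
\def\FF{\mathbb{F}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\Qbar{\overline{\mathbb{Q}}}
\def\calH{\mathcal{H}}
\def\calO{\mathcal{O}}
\def\calV{\mathcal{V}}
\def\gothm{\mathfrak{m}}
\DeclareMathOperator{\Diag}{Diag}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Slopes and simple spectrum of chaotic quantum maps}
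\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the multiplicities of the eigenvalues of quantized maps of the two-torus.
We prove that the quantized standard map and the quantized perturbed cat maps have simple spectrum in every dimension $N$, for every nonzero algebraic strength of the kick. For odd $N$, the eigenvalues of a given parity are moreover multiplicatively independent.

We also prove that the quantized baker's map has simple spectrum: in every even dimension when the Bloch angle is an algebraic irrational, in dimension twice any odd prime power for Saraceno's quantization, and in dimension $2p^n$ with $p\equiv 7 \bmod 8$ for the quantization of Balazs and Voros. The best previous bound for the multiplicities of the baker's map was $O(N/\log N)$. The proofs compute the absolute values of the eigenvalues at a non-archimedean place.
\end{abstract}
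\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $N$ be a positive integer (the inverse of Planck's constant), and write $e(x)=e^{2\pi i x}$. For a real number $\theta$ (the ``Bloch angle''), put
\[
F_{N,\theta}=N^{-1/2}\Big(e\big(-\tfrac{(j+\theta)(k+\theta)}{N}\big)\Big)_{0\le j,k<N},\qquad F_N=F_{N,0}.
\]
The quantization of an area-preserving map of $\RR^2/\ZZ^2$ is a sequence of unitary $N\times N$ matrices. Two families of such matrices are the usual test cases of quantum chaos.

The first consists of the \emph{kicked maps} $(x,y)\mapsto(tx-y-\varepsilon\sin(2\pi x-\phi),\,x)$, with $t\in\ZZ$ and $\varepsilon,\phi\in\RR$. They are quantized by
\[
U_N=F_N\cdot\Diag\Big(e\big(\tfrac{tj^2}{2N}\big)\exp\big(i\varepsilon N\cos(\tfrac{2\pi j}{N}-\phi)\big)\Big)_{0\le j<N}.
\]
Up to a linear change of coordinates, $t=2$ gives Chirikov's standard map, and $U_N$ is then the kicked rotor on the torus \cite{izrailev}. For $|t|>2$ one gets the perturbed cat maps \cite{matos-almeida}, which are analytic Anosov diffeomorphisms when $\varepsilon$ is small.

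The second comes from the \emph{baker's map}. For even $N$, it is quantized by
\[
B_{N,\theta}=F_{N,\theta}^{-1}\begin{pmatrix}F_{N/2,\theta}&0\\0&F_{N/2,\theta}\end{pmatrix}.
\]
The angle $\theta=0$ is that of Balazs and Voros \cite{balazs-voros}, and $\theta=\frac12$ is that of Saraceno \cite{saraceno}; for general angles see \cite{shou-vikram-galitski}.

The conjecture of Bohigas, Giannoni and Schmit \cite{bgs} predicts that, for a chaotic map, the eigenvalues in each symmetry class repel each other as those of a random matrix do. A much more basic question is whether they are distinct.

\begin{question}
\label{Q:simple}
Do $U_N$ and $B_{N,\theta}$ have simple spectrum? Are the eigenvalues in a symmetry class free of resonances, that is, of nontrivial multiplicative relations such as $\lambda_a\lambda_b=\lambda_c\lambda_d$?
\end{question}

Numerical work points to a positive answer. For instance, Shou \cite{shou} reports that $B_{N,0}$ appears to have simple spectrum for all even $N$ between $50$ and $10000$. Far less has been proved. The Weyl law in shrinking arcs of \cite{shou} bounds the multiplicities of $B_{N,0}$ by $O(N/\log N)$, and we know of no better bound for the baker's map or for a fixed nonlinear kicked map. The logarithm is the Ehrenfest time, at which semiclassical approximations break down; it appears in the same way for negatively curved manifolds \cite{nonnenmacher,zelditch}. Hyperbolicity alone cannot give more, because the linear cat maps do have multiplicities of order $N/\log N$ for infinitely many $N$ \cite{fnd}.

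The purpose of this paper is to approach Question~\ref{Q:simple} arithmetically.

\subsection{Main results}
For the kicked maps, we obtain simplicity in every dimension.

\begin{thm}
\label{T:A}
Suppose that $\varepsilon\neq0$, and that $\varepsilon$ and $e^{i\phi}$ are algebraic. Then $U_N$ has simple spectrum for every $t$ and every $N$.
\end{thm}

The proof is in Subsection~\ref{S:proof A}. The theorem covers explicit Anosov maps, for example $t=4$, $\phi=0$ and any small rational $\varepsilon\neq0$. It does not extend to all real $\varepsilon\ne0$; see Remark~\ref{R:crossings}.

When $\phi=0$ and $t$ is even, $U_N$ commutes with the parity $j\mapsto-j \bmod N$. We write $U_N^+$ and $U_N^-$ for its restrictions to even and to odd vectors.

\begin{thm}
\label{T:B}
Suppose that $\phi=0$, that $t$ is even, and that $\varepsilon\neq0$ is algebraic. Let $N\ge3$ be odd. Then the eigenvalues of $U_N^+$ are multiplicatively independent, and so are those of $U_N^-$.
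\end{thm}

The proof is in Subsection~\ref{S:proof B}. Thus there are no resonances of any order. By Weyl's equidistribution theorem, $\tr\big((U_N^\pm)^n\big)$ is distributed, as $n$ runs through the integers, exactly as a sum of $(N\pm1)/2$ independent uniform points of the unit circle. This is also the late-time behavior of a random matrix from a circular ensemble.

The baker's map has no kick, and for $\theta=0$ or $\frac12$ its entries are cyclotomic numbers. In these two cases there is no transcendental quantity to work with.

\begin{thm}
\label{T:C}
Let $q$ be a power of an odd prime $p$.
\begin{enumerate}
\item If $\theta$ is an algebraic irrational, then $B_{N,\theta}$ has simple spectrum for every even $N$.
\item Saraceno's matrix $B_{2q,1/2}$ has simple spectrum. More generally, if $N$ is even and $q\mid N$, every eigenvalue of $B_{N,1/2}$ has multiplicity at most $N/q$.
\item Every multiple eigenvalue of the Balazs--Voros matrix $B_{2q,0}$ is a root of unity. If $2$ has odd order modulo $p$, in particular if $p\equiv7\bmod 8$, then $B_{2q,0}$ has simple spectrum.
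\end{enumerate}
\end{thm}

The three parts are proved in Subsection~\ref{S:proof C1}, Corollary~\ref{C:Saraceno} and Theorem~\ref{T:BV}. The bound in (2) saves an arbitrary power of $\log N$ for almost all even $N$. We do not prove simplicity in \emph{all} even dimensions for $\theta=0$ or $\frac12$; in particular, $N=2^n$ remains open for these two angles. See Remark~\ref{R:other N}.

Saraceno's matrix commutes with the parity $j\mapsto N-1-j$. Within each parity we can exclude the resonances of lowest order.

\begin{thm}
\label{T:D}
Let $p\ge7$ be a prime with $p\equiv3\bmod4$, and let $\lambda_0,\dots,\lambda_{p-1}$ be the eigenvalues of $B_{2p,1/2}$ of a fixed parity. If $\lambda_a\lambda_b=\lambda_c\lambda_d$, then $\{a,b\}=\{c,d\}$.
\end{thm}

Equivalently, the $p(p-1)$ gaps between the eigenphases are pairwise distinct modulo $2\pi$. The proof is in Subsection~\ref{S:proof D}.

\subsection{Idea of the proofs}
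All the eigenvalues have complex absolute value $1$. We measure them with a non-archimedean valuation instead, and call their valuations the \emph{slopes} of the matrix. There are two steps.

(1) We conjugate the matrix to a product $\Delta_1W_1$ or $\Delta_1W_1\Delta_2W_2$, in which each $\Delta_j$ is diagonal with entries of increasing valuation and each $W_j$ is integral. For Theorems~\ref{T:A}, \ref{T:B} and \ref{T:C}(1), the valuation is supplied by transcendence theory. For the other results it is $p$-adic, and the $\Delta_j$ come from a triangular factorization of the Fourier matrix of order $q$.

(2) We show that the leading principal minors of the $W_j$ are units. This forces the slopes to be the valuations of the diagonal entries. For the baker's map at $p$, the $W_j$ record the cut along the discontinuity, and modulo $p$ they turn out to be moment matrices of Meixner polynomials.

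Resonances are excluded by computing one more term in the expansion of each eigenvalue. For $\theta=0$, about half of the slopes vanish, and the corresponding eigenvalues are treated with Kronecker's theorem. The method shows that eigenvalues are different; it says nothing about the distribution of their spacings.

\subsection{Relation with other works}
Kelmer \cite{kelmer} proved generic simplicity of the spectrum for a special family of perturbed toral automorphisms that preserve a co-isotropic submanifold. The closest precedent for Section~\ref{Sec:kicked} is Guarneri's proof \cite{guarneri} that the kicked rotor has no flat bands at primitive resonances. He continues the kick analytically until it is far from unitary, and uses the nonvanishing of one principal minor. Number theory has been used to exclude degeneracies and resonances for free fermions, whose levels are given by a formula \cite{shiraishi-tasaki,riddell-bertini}, and to decide whether a Floquet operator is periodic \cite{avg}.

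Lemma~\ref{L:slopes} is a finite-dimensional form of a technique from the study of $p$-adic slopes: one rescales the rows, reduces to a block triangular matrix, and concludes that the Newton and Hodge polygons meet at the end of each block. It is used for the $U_p$-operator by Wan, Xiao and Zhang \cite[\S6]{wxz}; see also \cite{dwx}. The expansion of minors of a Fourier matrix in powers of $1-e(1/p)$ goes back to Chebotar\"ev \cite{stevenhagen-lenstra}.

\subsection{Structure of the paper}
Section~\ref{Sec:linear algebra} contains two lemmas of linear algebra. Section~\ref{Sec:kicked} applies them to the kicked maps and to irrational Bloch angles. Section~\ref{Sec:Fourier} factors the Fourier matrix and the moment matrices at $p$. Section~\ref{Sec:Saraceno} determines the $p$-adic slopes of Saraceno's matrix and works out two examples, and Section~\ref{Sec:gaps} refines this computation to prove Theorem~\ref{T:D}. Section~\ref{Sec:BV} treats the matrix of Balazs and Voros.

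\subsection*{Conventions}
Rows and columns are numbered from $0$. We write $W[I,J]$ for the submatrix with rows $I$ and columns $J$. The field $\Qbar$ is the algebraic closure of $\QQ$ in $\CC$. We put $0^0=1$.

\section{Slopes of products of scaled matrices}
\label{Sec:linear algebra}

\subsection{Setup}
Let $K$ be an algebraically closed field with a valuation $v:K\to\RR\cup\{\infty\}$. Let $\calO$ be the valuation ring, $\gothm$ its maximal ideal, and $\FF$ the residue field. A congruence without a stated modulus is taken modulo $\gothm$. Recall that if $f\in\calO[z]$ has nonzero reduction $\bar f$, then the roots of $f$ in $\calO$ reduce to the roots of $\bar f$, with multiplicities.

Divide the index set of our matrices into consecutive blocks $I_0,\dots,I_{d-1}$. A \emph{scaling matrix} is a diagonal matrix $\Delta=\Diag(\delta_a)$ which is a scalar $\delta_a\in K^\times$ on $I_a$, where
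\[
v(\delta_0)<v(\delta_1)<\dots<v(\delta_{d-1}).
\]
A matrix $W$ over $\calO$ is \emph{admissible} if its principal minor on $I_0\cup\dots\cup I_a$ is a unit for each $a$. By Gaussian elimination, this holds if and only if
\[
W=LPR
\]
over $\calO$, with $L$ block lower unipotent, $R$ block upper unipotent, and $P$ block diagonal and invertible over $\calO$. The factorization is unique. We call the blocks $P_a(W)$ of $P$ the \emph{pivots} of $W$. Admissibility, and the reductions of $L,P,R$, depend only on $W$ modulo $\gothm$. If $C=\Diag(C_a)$ is block diagonal and invertible over $\calO$, then $CW$ is admissible with pivots $C_aP_a(W)$.

\begin{lemma}
\label{L:slopes}
Let $T=\Delta_1W_1$ or $T=\Delta_1W_1\Delta_2W_2$, with scaling matrices $\Delta_j$ and admissible matrices $W_j$. Let $\Gamma=\Diag(\gamma_a)$ be $\Delta_1$, respectively $\Delta_1\Delta_2$, and let $Q_a$ be $P_a(W_1)$, respectively $P_a(W_1)P_a(W_2)$.
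\begin{enumerate}
\item We have $T=H\Gamma Y$, where $H$ and $Y$ are integral, $H\equiv1$, and $Y$ is block upper triangular with diagonal blocks congruent to the $Q_a$.
\item Exactly $\#I_a$ eigenvalues $\lambda$ of $T$ have valuation $v(\gamma_a)$. For these, the reductions of $\lambda/\gamma_a$ are the eigenvalues of $Q_a\bmod\gothm$, with multiplicities.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $W_1=LPR$. Then $\Delta_1W_1=H_1\Delta_1PR$ with $H_1=\Delta_1L\Delta_1^{-1}$. Conjugation by $\Delta_1$ multiplies each block below the diagonal by an element of $\gothm$, so $H_1\equiv1$. This settles the first case. In the second,
\[
T=H_1\Gamma W',\qquad W'=(\Delta_2^{-1}PR\,\Delta_2)W_2\equiv PW_2 .
\]
So $W'$ is admissible with pivots congruent to the $Q_a$, and we apply the first case to $\Gamma W'$.

(2) The numbers $\lambda/\gamma_a$ are the roots of $\det(\gamma_azH^{-1}-\Gamma Y)$. Divide the $b$th block row by $\gamma_b$ if $b\le a$, and by $\gamma_a$ if $b>a$. The result is integral. Modulo $\gothm$, its $b$th block row is that of $-Y$ if $b<a$, of $z-Y$ if $b=a$, and of the scalar matrix $z$ if $b>a$. This reduction is block upper triangular, and its determinant is $\det(z-Q_a)$ times a nonzero constant and a power of $z$. Since $Q_a$ is invertible modulo $\gothm$, the assertion follows.
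\end{proof}

\begin{notation}
\label{N:l and r}
Suppose that all blocks have size one. For $1\le a\le d-1$, put $S_a=\{0,\dots,a-1\}$ and $S_a'=\{0,\dots,a-2,a\}$. For an admissible $W=LPR$, put
\[
\ell_a(W)=L_{a,a-1}=\frac{\det W[S_a',S_a]}{\det W[S_a,S_a]},\qquad
r_a(W)=R_{a-1,a}=\frac{\det W[S_a,S_a']}{\det W[S_a,S_a]}.
\]
We write $o(y)$ for any element whose valuation is strictly greater than $v(y)$.
\end{notation}

\begin{lemma}
\label{L:second term}
In Lemma~\ref{L:slopes}, suppose that $T=\Delta_1W_1\Delta_2W_2$ and that all blocks have size one. Write $\Delta_j=\Diag(\delta_{j,a})$ and $y_{j,a}=\delta_{j,a}/\delta_{j,a-1}$, and suppose that $v(y_{1,a})=v(y_{2,a})$ for all $a$. Let $\lambda_a$ be the eigenvalue of valuation $v(\gamma_a)$. Then, for $1\le a\le d-1$,
\[
\lambda_0\cdots\lambda_{a-1}=\Big(\prod_{b<a}\gamma_bQ_b\Big)\Big(1+y_{1,a}\,\ell_a(W_1)r_a(W_2)+y_{2,a}\,r_a(W_1)\ell_a(W_2)+o(y_{1,a})\Big).
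\]
For $a=d$ the same formula holds with the last factor replaced by $1$.
\end{lemma}

\begin{proof}
The case $a=d$ is the determinant of $T$. Let $a<d$, and let $\sigma_a$ be the $a$th elementary symmetric function of the eigenvalues. As $v(\lambda_a/\lambda_{a-1})=2v(y_{1,a})$, we have $\sigma_a=\lambda_0\cdots\lambda_{a-1}(1+o(y_{1,a}))$. By the Cauchy--Binet formula,
\[
\sigma_a=\sum_{\#I=\#J=a}\delta_{1,I}\det W_1[I,J]\;\delta_{2,J}\det W_2[J,I],\qquad \delta_{j,I}=\prod_{b\in I}\delta_{j,b}.
\]
The ratio $\delta_{j,I}/\delta_{j,S_a}$ is $1$ for $I=S_a$, is $y_{j,a}$ for $I=S_a'$, and is $o(y_{j,a})$ for all other $I$. The pairs $(S_a,S_a)$, $(S_a',S_a)$ and $(S_a,S_a')$ give the three displayed terms, and the remaining pairs go into the error.
\end{proof}

\section{Kicked maps and irrational Bloch angles}
\label{Sec:kicked}

\subsection{Valuations from transcendence}
\label{S:valuation}
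Let $A$ be a subgroup of $\RR$, and let $\chi:A\to\CC^\times$ be a homomorphism such that the numbers $\chi(x)$, $x\in A$, are linearly independent over $\Qbar$. Then
\[
v\Big(\sum_xc_x\chi(x)\Big)=-\max\{x: c_x\neq0\}\qquad(c_x\in\Qbar)
\]
is a valuation on the ring that they span. Extend it to the algebraic closure $K\subset\CC$ of the fraction field. Nonzero algebraic numbers are units, so distinct algebraic numbers remain distinct in $\FF$. We use two instances, both given by classical theorems \cite[Chapters 1 and 2]{baker}.
\begin{enumerate}
\item The Lindemann--Weierstrass theorem says that the exponentials of distinct algebraic numbers are linearly independent over $\Qbar$. So we may take $A=\Qbar\cap\RR$ and $\chi(x)=\exp(i\varepsilon Nx)$, for algebraic $\varepsilon\ne0$.
\item The Gelfond--Schneider theorem implies that $\tau=e(\theta/N)$ is transcendental when $\theta$ is an algebraic irrational. So we may take $A=\ZZ$ and $\chi(n)=\tau^n$.
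\end{enumerate}

Call a set of consecutive residues modulo $N$ an \emph{arc}. If $I$ and $J$ are arcs of the same length, then $F_N[I,J]$ is a multiple of a Vandermonde matrix with distinct nodes, up to scaling of its rows. Translating $I$ or $J$ multiplies its columns or rows by roots of unity. Hence
\begin{equation}
\label{E:arcs}
|\det F_N[I,J]| \text{ is nonzero and depends only on the length of the arcs.}
\end{equation}

\subsection{Proof of Theorem~\ref{T:A}}
\label{S:proof A}
Use the valuation of \ref{S:valuation}(1). Put $x_j=\cos(2\pi j/N-\phi)\in A$ and $c_j=e(tj^2/2N)$. Then $U_N$ is conjugate to $\Delta W$, where
\[
\Delta=\Diag(\chi(x_j)),\qquad W=\Diag(c_j)F_N .
\]
Order the indices by decreasing $x_j$, and take the level sets of $j\mapsto x_j$ as blocks. Then $\Delta$ is a scaling matrix. The number $x_j$ is a strictly decreasing function of the distance from $2\pi j/N$ to $\phi$ on the circle. So each block has one or two elements, and each $I_0\cup\dots\cup I_a$ is an arc. By \eqref{E:arcs}, $W$ is admissible. Its pivots have algebraic entries. By Lemma~\ref{L:slopes}, it suffices to show that a pivot of size two has distinct complex eigenvalues.

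Suppose that $\#I_a=2$, and let $I=I_0\cup\dots\cup I_{a-1}$. The two elements of $I_a$ are adjacent to the two ends of $I$ (or to each other, if $I$ is empty), so $I\cup\{j\}$ is an arc for both $j\in I_a$. The pivot is a Schur complement, and its entries are
\[
\pm\, c_j\,\frac{\det F_N[I\cup\{j\},I\cup\{k\}]}{\det F_N[I,I]}\qquad(j,k\in I_a).
\]
By \eqref{E:arcs}, these four numbers have the same complex absolute value $\rho>0$. Write the pivot as $\big(\begin{smallmatrix}w_1&w_2\\w_3&w_4\end{smallmatrix}\big)$. A double eigenvalue would give $(w_1-w_4)^2=-4w_2w_3$, hence $|w_1-w_4|=2\rho$, hence $w_4=-w_1$. The double eigenvalue would then be $0$. This is impossible, since the pivot is invertible. \qed

\subsection{Proof of Theorem~\ref{T:B}}
\label{S:proof B}
Keep the same valuation, and put $h=(N-1)/2$. Even vectors have coordinates $j=0,\dots,h$, and odd vectors have coordinates $j=1,\dots,h$. In these coordinates $N^{1/2}F_N$ acts by
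\[
\big(w_k\cos(2\pi jk/N)\big)_{j,k}\qquad\text{and}\qquad\big(-2i\sin(2\pi jk/N)\big)_{j,k},
\]
where $w_0=1$ and $w_k=2$ for $k>0$. Fix a parity, and let $d$ be the dimension. The restriction of $U_N$ is conjugate to $\Delta W$, where $\Delta=\Diag(\chi(x_j))$ is now a scaling matrix with blocks of size one, and $W$ is one of the two matrices above with its rows multiplied by nonzero algebraic numbers.

The function $\cos k\vartheta$ is a polynomial of degree $k$ in $\cos\vartheta$, and $\sin k\vartheta/\sin\vartheta$ is one of degree $k-1$. So a minor of $W$ formed from the first $a$ columns and any $a$ rows is a nonzero multiple of a Vandermonde determinant in distinct $x_j$. By the symmetry in $j$ and $k$, the same holds with rows and columns exchanged. Thus $W$ is admissible, and all $\ell_a(W)$ and $r_a(W)$ are nonzero algebraic numbers.

Let $y_1,\dots,y_{d-1}$ be the ratios of consecutive entries of $\Delta$. Their valuations are among the numbers
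\[
x_j-x_{j+1}=2\sin(\pi/N)\sin\big((2j+1)\pi/N\big),\qquad 0\le j<h.
\]
These are \emph{pairwise distinct}, because two odd integers cannot add up to the odd integer $N$.

Let $\lambda_0,\dots,\lambda_{d-1}$ be the eigenvalues in order of increasing valuation, and put $\Lambda_a=(\lambda_0\cdots\lambda_{a-1})^2$. Lemma~\ref{L:second term}, applied to $(\Delta W)^2$, gives
\[
\Lambda_a=M_a\big(1+u_ay_a+o(y_a)\big)\quad(1\le a<d),\qquad \Lambda_d=M_d,
\]
with $u_a=2\ell_a(W)r_a(W)\in\Qbar^\times$ and with $M_a$ in the group $\Qbar^\times\chi(A)$. Squaring a nontrivial multiplicative relation among the $\lambda_a$ gives a relation $\prod_{a=1}^d\Lambda_a^{n_a}=1$ with integers $n_a$ not all zero. Then $\prod M_a^{n_a}\equiv1$. The only element of $\Qbar^\times\chi(A)$ congruent to $1$ is $1$ itself, so
\[
\prod_{a<d}\big(1+u_ay_a+o(y_a)\big)^{n_a}=1 .
\]
If $n_a\ne0$ for some $a<d$, choose such an $a$ with $v(y_a)$ minimal. The left side is then $1+n_au_ay_a+o(y_a)\ne1$. So only $n_d$ is nonzero, and $v(\Lambda_d)=0$. But $v(\Lambda_d)=-2\sum_jx_j$, and this sum of cosines is $\frac12$ for even vectors and $-\frac12$ for odd vectors. This contradiction proves the theorem. \qed

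\begin{remark}
\label{R:crossings}
Fix $t$ and $N$, and $\phi$ with $e^{i\phi}$ algebraic. The discriminant of the characteristic polynomial of $U_N$ is an entire function of $\varepsilon$. By Theorem~\ref{T:A}, its nonzero real zeros form a discrete set of transcendental numbers. This set is nonempty when $\phi,t,N$ are as in Theorem~\ref{T:B}. Indeed, choose the eigenphases of each parity continuously in $\varepsilon$. The sum of the even ones is $\varepsilon N/2$ plus a constant, and the sum of the odd ones is $-\varepsilon N/2$ plus a constant. So the difference of some even and some odd eigenphase is unbounded for $\varepsilon>0$, and it must meet $2\pi\ZZ$.
\end{remark}

\subsection{Proof of Theorem~\ref{T:C}(1)}
\label{S:proof C1}
Use the valuation of \ref{S:valuation}(2), and put $m=N/2$. Up to scalars, we have
\[
F_{N,\theta}=\Diag(\tau^{-j})F_N\Diag(\tau^{-j}),\qquad F_{m,\theta}=\Diag(\tau^{-2j})F_m\Diag(\tau^{-2j}).
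\]
So $B_{N,\theta}$ is conjugate to a scalar multiple of $\Delta F_N^{-1}\Delta\Diag(F_m,F_m)$, where the $j$th entry of the diagonal matrix $\Delta$ is $\tau^{-j}$ for $0\le j<m$ and $\tau^{N-j}$ for $m\le j<N$. Reorder the indices as $m,\dots,N-1,0,\dots,m-1$. Then $\Delta$ is a scaling matrix with blocks of size one. Both $F_N^{-1}$ and $\Diag(F_m,F_m)$ are admissible by \eqref{E:arcs}. By Lemma~\ref{L:slopes}, the slopes are pairwise distinct. \qed

\section{The Fourier matrix at a prime dividing its order}
\label{Sec:Fourier}

\begin{notation}
From now on $p$ is an odd prime, $q>1$ is a power of $p$, and $v$ is a valuation on $\Qbar$ with $v(p)=1$. Let $\calV$ be the space of $\Qbar$-valued functions on $\ZZ/q\ZZ$, with coordinates $x=0,\dots,q-1$. For $\alpha\in(\ZZ/q\ZZ)^\times$, put
\[
\Phi^\alpha=q^{-1/2}\big(e(-\alpha xy/q)\big)_{x,y}.
\]
Its inverse is $\Phi^{-\alpha}$. We will often use that, for $a<q$, the class of $\binom xa$ modulo $p$ depends only on $x$ modulo $q$. This follows from $(1+X)^q=1+X^q$ in $\FF_p[X]$.
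\end{notation}

\begin{lemma}
\label{L:Fourier}
Let $\eta$ be a primitive $q$th root of unity, and put $\delta_a(\eta)=\prod_{l=0}^{a-1}(\eta^a-\eta^l)$ for $0\le a<q$. Then $\Delta_\eta=\Diag(\delta_a(\eta))$ is a scaling matrix with blocks of size one, and
\[
(\eta^{xy})_{x,y}=E_\eta\Delta_\eta E_\eta^{\mathsf T}
\]
for an integral lower unipotent matrix $E_\eta\equiv\big(\binom xa\big)_{x,a}$.
\end{lemma}

\begin{proof}
Let $E_\eta$ be the matrix of Gaussian binomial coefficients $\binom xa_\eta$. They are integer polynomials in $\eta$, and $\eta\equiv1$. Substitute $X=\eta^x$ in Gauss's identity
\[
X^y=\sum_a\binom ya_\eta\,\prod_{l<a}(X-\eta^l),
\]
and use $\prod_{l<a}(\eta^x-\eta^l)=\binom xa_\eta\delta_a(\eta)$. This gives the factorization. Finally,
\begin{equation}
\label{E:val delta}
v(\delta_a(\eta))=\sum_{l=1}^av(\eta^l-1)=\frac{p}{q(p-1)}\sum_{l=1}^ap^{v(l)},
\end{equation}
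which increases strictly with $a$.
\end{proof}

The next lemma is the orthogonality relation for Meixner polynomials, read in characteristic $p$.

\begin{lemma}
\label{L:Meixner}
Let $z\in\FF\setminus\{0,1\}$.
\begin{enumerate}
\item Let $c\ge0$ and $s\ge1$ be integers with $p\nmid s$. The matrix
\[
\Big(\sum_{n=0}^{q-1}z^n\binom{c+sn}{a}\binom{c+sn}{b}\Big)_{0\le a,b<q}
\]
over $\FF$ equals $L\Diag(P_a)L^{\mathsf T}$, with $L$ lower unipotent and
\[
P_a=\frac{1-z^q}{1-z}\Big(\frac{s^2z}{(1-z)^2}\Big)^a\neq0 .
\]
\item The matrix $\big(\sum_{n=0}^{p-1}z^n(1+2n)^{a+b}\big)_{0\le a,b<p}$ has a factorization of the same shape, with nonzero pivots and with $L_{a,a-1}=a^2\,\frac{1+z}{1-z}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Work in $\FF[X_1,X_2]/(X_1^q,X_2^q)$, where $(1+X_j)^q=1$. Put $X_j'=(1+X_j)^s-1$ and $w=z/(1-z)$. Summing a geometric progression, we find that the generating series of the matrix is
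\[
(1+X_1)^c(1+X_2)^c\,\frac{1-z^q}{1-z(1+X_1')(1+X_2')}.
\]
The denominator equals
\[
(1-z)\Big((1-wX_1')(1-wX_2')-\frac{z}{(1-z)^2}X_1'X_2'\Big).
\]
Expanding its inverse, we see that the series is $\sum_{k<q}P_kf_k(X_1)f_k(X_2)$, where
\[
f_k(X)=\frac{(1+X)^c(X'/s)^k}{(1-wX')^{k+1}}=X^k+\cdots .
\]
Take $L_{a,k}$ to be the coefficient of $X^a$ in $f_k$. Note that $1-z^q=(1-z)^q\ne0$.

(2) Take $q=p$, $c=1$ and $s=2$, and substitute for $1+X_j$ the truncated exponential $e^{X_j}$, which is defined modulo $X_j^p$. The coefficient of $X_1^aX_2^b$ becomes the $(a,b)$-entry of our matrix divided by $a!\,b!$, and $f_k$ becomes
\[
\tilde f_k=X^k\big(1+(k+1)(1+2w)X+\cdots\big).
\]
So the pivots are $(k!)^2P_k$, and $L_{a,k}$ is $a!/k!$ times the coefficient of $X^a$ in $\tilde f_k$. Since $1+2w=\frac{1+z}{1-z}$, the formula for $L_{a,a-1}$ follows.
\end{proof}

\section{Explicit computation of the slopes of Saraceno's map}
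\label{Sec:Saraceno}

\subsection{Antiperiodic functions}
Let $\calH_n$ be the space of $\Qbar$-valued functions $\psi$ on the odd integers with $\psi(x+2n)=-\psi(x)$. We identify $\psi$ with the vector $(\psi(1),\psi(3),\dots,\psi(2n-1))$. For $\beta$ prime to $2n$, put
\[
(G_n^\beta\psi)(y)=n^{-1/2}\sum_{x\text{ odd},\ x\bmod 2n}e\big(-\tfrac{\beta xy}{4n}\big)\psi(x).
\]
Then $G_n^1=F_{n,1/2}$, and $G_n^{-\beta}$ is the inverse of $G_n^\beta$. For $N=2m$, put
\[
A_N^\beta=\Diag(G_m^\beta,G_m^\beta),\qquad B_N^{[\beta]}=G_N^{-\beta}A_N^\beta,\qquad B_N=B_N^{[1]}=B_{N,1/2}.
\]
Up to a sign coming from $\sqrt2$, the matrix $B_N^{[\beta]}$ is the Galois conjugate of $B_N$ under $e(\frac1{4N})\mapsto e(\frac\beta{4N})$.

For $z=\pm i$, let $\calH_N^z$ be the subspace on which $\psi(x+N)=z\psi(x)$. It consists of the vectors whose second half is $z$ times their first half, and $\calH_N=\calH_N^i\oplus\calH_N^{-i}$. The operator $A_N^\beta$ preserves $\calH_N^z$ and acts on the first half by $G_m^\beta$.

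\subsection{Separating the prime $p$}
\label{S:CRT}
Let $N=qN'$ with $N'=2m'$ and $p\nmid N'$. Choose integers $\alpha,\beta$ with $4N'\alpha+q\beta=1$. By the Chinese remainder theorem, multiplication of functions gives isomorphisms
\[
\calV\otimes\calH_{N'}\cong\calH_N,\qquad\calV\otimes\calH_{m'}\cong\calH_m .
\]
The first carries $\calV\otimes\calH_{N'}^z$ onto $\calH_N^{z^q}$. Since $\frac1{4N}=\frac\alpha q+\frac\beta{4N'}$ and $\frac1{4m}=\frac{2\alpha}q+\frac\beta{4m'}$, we have
\begin{equation}
\label{E:CRT}
G_N^1=\Phi^\alpha\otimes G_{N'}^\beta,\qquad G_m^1=\Phi^{2\alpha}\otimes G_{m'}^\beta .
\end{equation}

Cutting a vector into halves does not respect these tensor products. To describe the discrepancy, let $c$ run over the odd integers in $(0,N')$. Let $\varphi_{z,c}\in\calH_{N'}^z$ be the function supported on $c+N'\ZZ$ with $\varphi_{z,c}(c+N'n)=z^n$. These functions form a basis of $\calH_{N'}$, and the change from the standard basis is invertible over $\calO$. Let $M_{z,c}$ be the diagonal operator on $\calV$ whose entry at the class of $c+N'n$ is $z^n$, for $0\le n<q$. Define $M$ on $\calV\otimes\calH_{N'}$ by
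\[
M(u\otimes\varphi_{z,c})=M_{z,c}u\otimes\varphi_{z,c}.
\]

\begin{proposition}
\label{P:model}
We have $B_N=(\Phi^{-\alpha}\otimes G_{N'}^{-\beta})\,M\,(\Phi^{2\alpha}\otimes A_{N'}^\beta)\,M^{-1}$.
\end{proposition}

\begin{proof}
By \eqref{E:CRT}, we must show that $A_N^1M=M(\Phi^{2\alpha}\otimes A_{N'}^\beta)$. Let $\varphi_c\in\calH_{m'}$ be the standard basis vector, so that $\varphi_c(c+N'n)=(-1)^n$. Write $G_{m'}^\beta\varphi_c=\sum_{c'}g_{c'c}\varphi_{c'}$. Then $A_{N'}^\beta\varphi_{z,c}=\sum_{c'}g_{c'c}\varphi_{z,c'}$.

The function $\psi=M(u\otimes\varphi_{z,c})$ lies in $\calH_N^{z^q}$. At $x=c+N'n$, $0\le n<q$, it takes the value $z^{2n}u(x)=(-1)^nu(x)$, and it vanishes at the other odd integers in $(0,N)$. So its first half is $u\otimes\varphi_c\in\calH_m$. By \eqref{E:CRT}, the first half of $A_N^1\psi$ is $\sum_{c'}g_{c'c}\,\Phi^{2\alpha}u\otimes\varphi_{c'}$. This is also the first half of $M(\Phi^{2\alpha}u\otimes A_{N'}^\beta\varphi_{z,c})$. Both vectors lie in $\calH_N^{z^q}$, so they are equal.
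\end{proof}

\begin{theorem}
\label{T:slopes Saraceno}
Keep the notation of \ref{S:CRT}. The slopes of $B_N$ are the $q$ distinct numbers
\[
-v(q)+\frac{2p}{q(p-1)}\sum_{l=1}^ap^{v(l)},\qquad a=0,\dots,q-1,
\]
each with multiplicity $N'$. After division by a common scalar, the $N'$ eigenvalues of a given slope are congruent to the eigenvalues of $B_{N'}^{[\beta]}$, with multiplicities.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{L:Fourier} to $\eta_1=e(\alpha/q)$ and $\eta_2=e(-2\alpha/q)$. Write $E_j$ and $\Delta_j$ for the resulting matrices tensored with the identity of $\calH_{N'}$. We use $q$ blocks of size $N'$. By Proposition~\ref{P:model},
\[
E_1^{-1}B_NE_1=q^{-1}\Delta_1W_1\Delta_2W_2,
\]
where
\[
W_1=(1\otimes G_{N'}^{-\beta})\,E_1^{\mathsf T}ME_2,\qquad W_2=(1\otimes A_{N'}^\beta)\,E_2^{\mathsf T}M^{-1}E_1 .
\]
The matrices $G_{N'}^{-\beta}$ and $A_{N'}^\beta$ are invertible over $\calO$, as $p\nmid N'$. Modulo $\gothm$, the matrix $E_1^{\mathsf T}ME_2$ is the direct sum over $(z,c)$ of the matrices of Lemma~\ref{L:Meixner}(1), with $s=N'$. The same holds for $E_2^{\mathsf T}M^{-1}E_1$, with $z$ replaced by $z^{-1}$.

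For both $z=i$ and $z=-i$ we have $z/(1-z)^2=-\frac12$. So these two matrices are admissible, and their $a$th pivots are congruent to $(-N'^2/2)^aC_+$ and $(-N'^2/2)^aC_-$, where $C_\pm$ acts on $\calH_{N'}^z$ as the scalar $(1-z^{\pm q})/(1-z^{\pm1})$. We have $C_+C_-=1$, because $(1-i)(1+i)=2$ occurs in both the numerator and the denominator. Also $C_\pm$ commutes with $A_{N'}^\beta$. Therefore
\[
P_a(W_1)P_a(W_2)\equiv(N'^4/4)^a\,G_{N'}^{-\beta}C_+A_{N'}^\beta C_-=(N'^4/4)^aB_{N'}^{[\beta]}.
\]
Lemma~\ref{L:slopes} and \eqref{E:val delta} now give the theorem.
\end{proof}

\begin{example}
\label{Ex:small}
We have $G_1^1=-i$ and $G_2^1=2^{-1/2}e(-\frac18)\big(\begin{smallmatrix}1&-i\\-i&1\end{smallmatrix}\big)$. So $B_2$ has eigenvalue $1$ on the even vector $(1,1)$, and eigenvalue $-i$ on the odd vector $(1,-1)$.

For $N=4$, put $s_1=1/\sin\frac\pi8$ and $s_3=1/\sin\frac{3\pi}8$, so that $s_1^2=4+2\sqrt2$ and $s_3^2=4-2\sqrt2$. On even and on odd vectors, $4e(-\frac18)B_4$ acts by
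\[
\begin{pmatrix}-is_1\pm s_3&-is_3\pm s_1\\ s_1\pm is_3&-s_3\mp is_1\end{pmatrix}.
\]
The characteristic polynomials are $X^2+2is_1X-16$ and $X^2+2s_3X+16$. Their discriminants are $8(6-\sqrt2)$ and $-8(6+\sqrt2)$, and their resultant is $512$. Since $6\pm\sqrt2$ has norm $34$, the eigenvalues of $B_4$ are distinct modulo every prime not lying above $2$ or $17$.
\end{example}

\begin{corollary}
\label{C:Saraceno}
\begin{enumerate}
\item If $N$ is even and $q\mid N$, the multiplicities of $B_N$ are at most $N/q$.
\item If $B_{N'}$ has simple spectrum, then so does $B_{qN'}$, for all powers $q$ of all but finitely many primes $p$.
\item The spectrum of $B_{2q}$ is simple for every odd $p$, and that of $B_{4q}$ is simple for every odd $p\ne17$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), enlarge $q$ so that $p\nmid N/q$ and apply Theorem~\ref{T:slopes Saraceno}. The same theorem shows that $B_{qN'}$ has simple spectrum whenever $p\nmid N'$ and the discriminant of the characteristic polynomial of $B_{N'}$ is a unit at all places above $p$, since this condition passes to $B_{N'}^{[\beta]}$. This gives (2), and with Example~\ref{Ex:small} it gives (3).
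\end{proof}

\begin{remark}
\label{R:other N}
Iterating (2) yields dimensions with any number of prime factors in which the spectrum is simple. It does not reach every $N$, because distinct eigenvalues of $B_{N'}$ may become congruent modulo $p$. Nor does the argument apply at $p=2$, where $z=\pm i$ reduces to $1$ and Lemma~\ref{L:Meixner} is not available.
\end{remark}

\section{Improving the expansion: non-degenerate gaps}
\label{Sec:gaps}

For $N=2p$, the slopes of Theorem~\ref{T:slopes Saraceno} are $-1+\frac{2a}{p-1}$. They form an arithmetic progression, so they cannot by themselves rule out resonances. We need the next term, and for this we use a factorization of the Fourier matrix in which only the diagonal factor is ramified.

\subsection{Gauss sums}
In this section $q=p$ and $N'=2$. Embed $\Qbar$ in $\overline\QQ_p$ compatibly with $v$, and extend scalars. Let $\eta=e(\alpha/p)$, and let $\varpi\in\QQ_p(\eta)$ satisfy $\varpi^{p-1}=-p$ and $\varpi\equiv\eta-1\bmod\varpi^2$. Let $\omega:\FF_p\to\ZZ_p$ be the Teichm\"uller lift. There is a unique expansion
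\[
\eta^x=\sum_{a=0}^{p-1}g_a\,\omega(x)^a\qquad(x\in\FF_p),
\]
and we claim that
\begin{equation}
\label{E:Gauss}
g_a/\varpi^a\in\ZZ_p^\times,\qquad g_a/\varpi^a\equiv1/a!.
\end{equation}
Indeed, $g_0=1$ and $g_{p-1}=-p/(p-1)$. For $0<a<p-1$ we have $(p-1)g_a=\sum_{x\ne0}\omega(x)^{-a}\eta^x$. Stickelberger's congruence \cite[Chapter 1, Theorem 2.1]{lang} says that this Gauss sum is $-\varpi^a/a!$ modulo $\varpi^{a+1}$. The automorphism $\eta\mapsto\eta^c$ multiplies $g_a$ by $\omega(c)^a$ and $\varpi$ by $\omega(c)$, so $g_a/\varpi^a\in\QQ_p$. This proves the claim.

With $E=(\omega(x)^a)_{x,a}\in\mathrm{GL}_p(\ZZ_p)$, we obtain
\begin{equation}
\label{E:Teich}
p^{1/2}\Phi^{-\alpha}=E\Diag(g_a)E^{\mathsf T},\qquad p^{1/2}\Phi^{2\alpha}=E\Diag\big(\omega(-2)^ag_a\big)E^{\mathsf T}.
\end{equation}

\begin{proposition}
\label{P:second term}
Let $\lambda_0,\dots,\lambda_{p-1}$ be the eigenvalues of $B_{2p}$ of a fixed parity, in order of increasing valuation. There are units $u_a\in\ZZ_p[i]^\times$ and integers $n_a$ such that
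\[
p\lambda_a=\varpi^{2a}u_a\Big(1+\varpi\big(-2(3a^2+3a+1)+in_a\big)+o(\varpi)\Big).
\]
\end{proposition}

\begin{proof}
The parity on $\calH_n$ is $(J_n\psi)(x)=-\psi(-x)$. So $J_{2p}=\iota\otimes J_2$, where $(\iota u)(x)=u(-x)$. Let $Z$ be the translation by $2$ on $\calH_2$. It acts on $\calH_2^z$ as $z$, and it satisfies $Z^2=-1$ and $J_2ZJ_2=Z^{-1}$. The operator $M$ has entry $Z^n$ at the class of $1+2n$, for $0\le n<p$.

Put $h=(p-1)/2$ and $M_0=M(1\otimes Z^{-h})$. Since $A_2^\beta$ is a scalar, we may replace $M$ by $M_0$ in Proposition~\ref{P:model}. The entry of $M_0$ at the class of $2n$ is $Z^n$ for $|n|\le h$, so $M_0$ commutes with $J_{2p}$. By \eqref{E:Teich},
\[
pE^{-1}B_{2p}E=\big(\Diag(g_a)\otimes B_2^{[\beta]}\big)\,W_1\,\Diag\big(\omega(-2)^ag_a\big)\,W_2,
\]
where $W_1=E^{\mathsf T}M_0E$ and $W_2=E^{\mathsf T}M_0^{-1}E$ have entries in $\ZZ_p$. Apply Lemma~\ref{L:Meixner}(2) on each eigenspace of $Z$, noting that $\frac{1+z}{1-z}=z$ for $z=\pm i$. We find that $W_1$ and $W_2$ are admissible for blocks of size two, and that in their factorizations $LPR$,
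\begin{equation}
\label{E:subdiagonal}
L_{a,a-1}\equiv R_{a-1,a}\equiv a^2Z\ \text{ for }W_1,\qquad L_{a,a-1}\equiv R_{a-1,a}\equiv a^2Z^{-1}\ \text{ for }W_2 .
\end{equation}

In the new basis, the parity is the block diagonal matrix $\Diag((-1)^aJ_2)$. It commutes with all four factors above. By uniqueness, it also commutes with the factors $L,P,R$ of $W_1$ and of $W_2$. Each of its two eigenspaces meets each block in a line. On one eigenspace, we therefore get a product $\Delta_1W_1\Delta_2W_2$ with blocks of size one, whose pivots lie in $\ZZ_p^\times$. By \eqref{E:subdiagonal},
\[
\ell_a(W_1)r_a(W_2)\equiv r_a(W_1)\ell_a(W_2)\equiv a^4 .
\]
The $a$th entry of $\Delta_1$ is $g_a$ times an eigenvalue of $B_2^{[\beta]}$, and the two eigenvalues alternate with $a$. By Example~\ref{Ex:small}, they are fourth roots of unity with ratio $\pm i$. So \eqref{E:Gauss} gives
\[
y_{1,a}=\pm i\varpi/a+o(\varpi),\qquad y_{2,a}=-2\varpi/a+o(\varpi).
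\]
The last factor in Lemma~\ref{L:second term} is thus $1+\varpi a^3(-2\pm i)+o(\varpi)$. This expression is also correct for $a=0$ and $a=p$, where the factor is $1$. Dividing the formula for $a+1$ by the formula for $a$ proves the proposition.
\end{proof}

\subsection{Proof of Theorem~\ref{T:D}}
\label{S:proof D}
Number the eigenvalues as in Proposition~\ref{P:second term}, and suppose that $\lambda_a\lambda_b=\lambda_c\lambda_d$. Comparing valuations gives $a+b=c+d$. The unit $u_au_b/(u_cu_d)$ is then congruent to $1$. It lies in the unramified ring $\ZZ_p[i]$, so it is congruent to $1$ modulo $p$, and hence equals $1+o(\varpi)$. We may therefore compare the coefficients of $\varpi$ in $\FF_p(i)$. As $p\equiv3\bmod4$, the elements $1$ and $i$ are linearly independent over $\FF_p$, and we get
\[
6(a^2+b^2)\equiv6(c^2+d^2)\pmod p .
\]
Since $p>3$, it follows that $ab\equiv cd\pmod p$. So $(X-a)(X-b)=(X-c)(X-d)$ in $\FF_p[X]$. All four indices lie in $[0,p)$, hence $\{a,b\}=\{c,d\}$. \qed

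\section{The quantization of Balazs and Voros}
\label{Sec:BV}

\subsection{A quadratic pencil}
Let $N=2q$ and $h=(q-1)/2$. In exponents of $\Phi$ and in arguments of functions on $\ZZ/q\ZZ$, the symbol $\frac12$ denotes the inverse of $2$ modulo $q$. Define operators on $\calV$ by
\[
S=\Diag\big((-1)^x\big)_{0\le x<q},\qquad D=\Phi^{-1/2}\Phi^1,\qquad G=\Phi^{-1/2}S\Phi^1S .
\]
Here $(Du)(x)=u(x/2)$, and the entries of $G$ lie in $\QQ(e(1/q))$.

Write a function on $\ZZ/2q\ZZ$ as $u(j)+(-1)^jw(j)$, with $u,w\in\calV$. Its two halves are $u+Sw$ and $u-Sw$. Using $e(\frac1{2q})=-e(\frac{h+1}{q})$, we find that in these coordinates
\[
\Diag(F_q,F_q)(u,w)=(\Phi^1u,\,S\Phi^1Sw),\qquad
F_{2q}(u,w)=\tfrac1{\sqrt2}\big(\Phi^{1/2}(u+w),\,\Phi^{1/2}(u-w)\big).
\]
Put $\mu=\lambda/\sqrt2$. Then $\det(B_{2q,0}-\lambda)$ is a nonzero constant multiple of
\begin{equation}
\label{E:pencil}
f(\mu)=\det\begin{pmatrix}D-\mu&-\mu\\-\mu&G+\mu\end{pmatrix}=\det\big(G(D-\mu)+\mu(D-2\mu)\big).
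\end{equation}

\begin{proposition}
\label{P:BV}
Let $v$ be any valuation on $\Qbar$ with $v(p)=1$. The polynomial $f$ has $q-1$ roots of pairwise distinct nonzero valuations. Its other $q+1$ roots are units, and their reductions are
\[
2^{-b}\quad(0\le b<h),\qquad 2^{-b-1}\quad(h<b<q),\qquad\text{and the two roots of }2\mu^2=1 .
\]
\end{proposition}

\begin{proof}
Apply Lemma~\ref{L:Fourier} to $\eta_1=e(\frac{h+1}{q})$ and $\eta_2=e(-\frac1q)$. Then
\[
E_1^{-1}GE_1=q^{-1}\Delta_1(E_1^{\mathsf T}SE_2)\Delta_2(E_2^{\mathsf T}SE_1).
\]
By Lemma~\ref{L:Meixner}(1) with $z=-1$, $c=0$ and $s=1$, both matrices in parentheses are admissible, with pivots congruent to $(-\frac14)^a$. By Lemma~\ref{L:slopes}(1), we have $E_1^{-1}GE_1=H\Gamma Y$, where $H\equiv1$, the matrix $Y$ is integral and upper triangular with diagonal entries congruent to $1$, and $\Gamma$ has entries
\[
\gamma_a=q^{-1}16^{-a}\delta_a(\eta_1)\delta_a(\eta_2).
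\]
We have $\delta_h(\eta_2)\delta_h(\eta_2^{-1})=\prod_{l=1}^{q-1}(1-\eta_2^l)=q$. Since $\eta_2^{-1}=\eta_1^2$, we also have $\delta_h(\eta_2^{-1})/\delta_h(\eta_1)\equiv2^h$. As $2^{2h}\equiv1$, it follows that $\gamma_h\equiv2^{-h}$. In particular, $v(\gamma_a)$ is negative for $a<h$ and positive for $a>h$.

Put $D'=E_1^{-1}DE_1$. In $\FF[X]/(X^q)$ we have $(1+X)^{(h+1)x}=\sum_b\binom xb((1+X)^{h+1}-1)^b$. So $D'$ is upper triangular modulo $\gothm$, with diagonal entries $2^{-b}$. Up to a unit, $f(\mu)$ is the determinant of
\[
\Gamma Y(D'-\mu)+\mu H^{-1}(D'-2\mu).
\]
We rescale the rows of this matrix in three ways. Each time the result is integral and its reduction is upper triangular, so we record only the diagonal entries of the reduction.
\begin{itemize}
\item Let $a<h$ and $\mu=\gamma_az$. Divide row $b$ by $\gamma_a\gamma_{\min(a,b)}$. The entries are $-z$ for $b<a$, then $-z(1+2z)$ for $b=a$, and $-2z^2$ for $b>a$.
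\item Let $a>h$ and $\mu=\gamma_az$. Divide row $b$ by $\gamma_{\min(a,b)}$. The entries are $2^{-b}$ for $b<a$, then $2^{-a}(1+z)$ for $b=a$, and $2^{-b}z$ for $b>a$.
\item Keep the variable $\mu$, and divide row $b$ by $\gamma_b$ for $b<h$. The entries are $2^{-b}-\mu$ for $b<h$, and $\mu(2^{-b}-2\mu)$ for $b>h$. The entry for $b=h$ is
\[
2^{-h}(2^{-h}-\mu)+\mu(2^{-h}-2\mu)=1-2\mu^2 .
\]
\end{itemize}
The first two cases give exactly one root of valuation $v(\gamma_a)$ for each $a\neq h$. The third gives the unit roots.
\end{proof}

\begin{theorem}
\label{T:BV}
Every multiple eigenvalue of $B_{2q,0}$ is a root of unity. If $2$ has odd order modulo $p$, there is no multiple eigenvalue.
\end{theorem}

\begin{proof}
Let $\lambda=\sqrt2\mu$ be a multiple eigenvalue. By Proposition~\ref{P:BV}, it is a unit at every place above $p$. By \eqref{E:pencil}, it is a root of the monic polynomial
\[
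\det\Big(\lambda^2+\lambda\,\frac{G-D}{\sqrt2}-GD\Big).
\]
At the places not above $p$, the matrices $\Phi^\alpha$ are integral. Since $S\equiv1\pmod2$, so is $(G-D)/2$. Hence $\lambda$ is an algebraic integer. The entries of $B_{2q,0}$ lie in a cyclotomic field, where complex conjugation commutes with all automorphisms. So every Galois conjugate of $B_{2q,0}$ is unitary, and all conjugates of $\lambda$ have absolute value $1$. By Kronecker's theorem, $\lambda$ is a root of unity.

Now suppose that the subgroup $\langle2\rangle\subset\FF_p^\times$ has odd order. The two roots of $2\mu^2=1$ in $\FF$ are distinct. So Proposition~\ref{P:BV} shows that \emph{every multiple root of $f$ reduces to an element of $\langle2\rangle$}. In particular, the reduction of $\lambda^2=2\mu^2$ has odd order. A root of unity that reduces to $1$ has $p$-power order, so $\lambda^2$ itself has odd order $n$, and $\lambda\in\QQ(e(1/n))$.

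As $nq$ is odd, there is an automorphism of $\Qbar$ that fixes $e(1/nq)$ and sends $\sqrt2$ to $-\sqrt2$. It fixes the coefficients of $f$ and sends $\mu$ to $-\mu$. So $-\mu$ is also a multiple root of $f$. Both $\mu$ and $-\mu$ then reduce into $\langle2\rangle$, which gives $-1\in\langle2\rangle$, a contradiction.
\end{proof}

If $p\equiv7\bmod8$, then $2$ is a square modulo $p$ and $(p-1)/2$ is odd, so $2$ has odd order. This completes the proof of Theorem~\ref{T:C}.

\end{document}
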